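# Higher systolic inequalities in every dimension, with sharp stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abbondandolo, Lange and Mazzucchelli proved that, on closed 3-manifolds, Besse contact forms are the $C^3$-local maximizers of the higher systolic ratios. We determine the local maximizers in every dimension, in the $C^2$-topology, and prove a stability estimate with sharp exponents. In dimension three we only assume that the Reeb vector fields are $C^1$-close, with no bound on the contact form. This statement and the stability estimate are new even for Zoll forms. We also determine the local maximizers of the higher capacity ratios among smooth strongly convex bodies in every dimension.

## 1. Introduction

Let $Y$ be a closed connected manifold of dimension $2n-1\ge3$. A smooth contact form $\lambda$ has Reeb field $R_\lambda$, Reeb flow $\phi^t_\lambda$ and volume $\operatorname{vol}(\lambda)=\int_Y|\lambda\wedge d\lambda^{n-1}|$. Periods of closed orbits need not be minimal. The form is *Besse* if all its orbits are closed. They then have a common period [Wa]. It is *Zoll* if they all have the same minimal period.

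For a compact invariant set $A\subset\operatorname{Fix}\phi_\lambda^t$, let $\nu(A)$ be the number of orbits in $A$. Following [ALM], put
$$\tau_k(\lambda)=\inf\Big\{\tau>0:\sum_{0<t\le\tau}\nu(\operatorname{Fix}\phi^t_\lambda)\ge k\Big\},\qquad \rho_k(\lambda)=\frac{\tau_k(\lambda)^n}{\operatorname{vol}(\lambda)}.$$

For $n\geq3$, the short orbits of a Besse form may come in continuous families, and then $\tau_k$ never reaches the common period. To cover these forms too, let $\hat\nu(A)$ be the sum of the Fadell–Rabinowitz indices of the components of $A$ (see §5). An isolated orbit counts $1$, and a connected contact submanifold of dimension $2m-1$ counts $m$. Define $\hat\tau_k$ and $\hat\rho_k$ using $\hat\nu$ in place of $\nu$. Then $\tau_k\le\hat\tau_k$, with equality for nondegenerate forms. Local maximizers are always required to have finite ratio.

### Previous results

* **Besse forms, dimension 3.** The $C^3$-local maximizers of $\rho_k$ are the Besse forms with exactly $k-1$ closed orbits, iterates included, shorter than the minimal common period [ALM].
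* **Zoll forms, all dimensions.** After [APB, ABHS, BK], Abbondandolo and Benedetti [AB] proved that Zoll forms are $C^3$-local maximizers of $\rho_1$. Abbondandolo, Benedetti and Edtmair [ABE] improved $C^3$ to $C^2$ and showed that $C^1$ fails. Sanjay [Sa] treats Zoll odd-symplectic forms.
* **Higher capacities in $\mathbb R^4$.** Baracco, Bernardi, Lange and Mazzucchelli [BBLM] used [ALM] to find the $C^3$-local maximizers of the higher Ekeland–Hofer capacity ratios.

To my knowledge, these are the best previous results.

### New results

Let $\lambda_0$ be Besse, with Reeb field $R_0$ and $\xi=\ker\lambda_0$. Fix a flow-invariant complex structure $J$ on $\xi$ compatible with $d\lambda_0$. We use the invariant metric $\lambda_0^2+d\lambda_0(\cdot,J\cdot)$. Set
$$\delta=\delta(\lambda)=\|R_\lambda-R_0\|_{C^1}.$$
Call $\lambda$ *$\Lambda$-tame* if
$$|\lambda|\le\Lambda,\qquad |d\lambda|\le\Lambda,\qquad d\lambda(v,Jv)\ge\Lambda^{-1}|v|^2\quad(v\in\xi).$$
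This is not a smallness condition. Fix any $\Lambda$ large enough that a $C^1$-neighbourhood of $\lambda_0$ consists of $\Lambda$-tame forms. A contact form is **admissible** if it is $\Lambda$-tame or if $\dim Y=3$. Forms $C^2$-close to $\lambda_0$ are admissible and have small $\delta$.

Let $T$ be any common period of $\lambda_0$. Fix a compact interval around $T$ in $(0,\infty)$ that contains no other period of $\lambda_0$. Let $T_-$ and $T_+$ be the least and greatest periods of $\lambda$ in this interval.

**Theorem A.** *There are $\delta_0,c>0$ such that, for every admissible $\lambda$ with $\delta\le\delta_0$, the periods $T_\pm$ exist and*
$$\Big(\frac{T_-}{T}\Big)^n+c\,\frac{(T_+-T_-)^n}{\delta^{\,n-1}}\ \le\ \frac{\operatorname{vol}(\lambda)}{\operatorname{vol}(\lambda_0)}\ \le\ \Big(\frac{T_+}{T}\Big)^n-c\,\frac{(T_+-T_-)^n}{\delta^{\,n-1}}.\tag{1}$$
*If $T_-=T_+$, then a diffeomorphism pulls $\lambda$ back to a constant multiple of $\lambda_0$. If $\lambda$ is $\Lambda$-tame, then a diffeomorphism pulls it back to $F\lambda_0$ with $\min F=T_-/T$ and $\max F=T_+/T$.*

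When $\delta=0$, the remainder in (1) is read as $0$.

**Theorem B.** *Let $k\ge1$ and $2\le \ell\le\infty$.*

1. *A contact form $\lambda_0$ is a $C^\ell$-local maximizer of $\rho_k$ if and only if it is Besse and has exactly $k-1$ closed orbits, iterates included, shorter than its minimal common period $T$.*
2. *It is a $C^\ell$-local maximizer of $\hat\rho_k$ if and only if it is Besse and has a common period $T$ with $\sum_{0<t<T}\hat\nu(\operatorname{Fix}\phi_{\lambda_0}^t)=k-1$. In particular, every Besse form locally maximizes some $\hat\rho_k$.*
3. *In case 1, every admissible $\lambda$ with $\delta$ small satisfies*
$$\rho_k(\lambda)\le\rho_k(\lambda_0)-c\,(T_+-T_-)^n/\delta^{\,n-1}.$$
*Moreover $\rho_k(\lambda)=\rho_k(\lambda_0)$ if and only if a diffeomorphism pulls $\lambda$ back to a constant multiple of $\lambda_0$. The same holds for $\hat\rho_k$ in case 2.*

**Proposition C.** *The remainder in (1) is sharp up to the constant. The maximizers in Theorem B(1) are not local maximizers in $C^{1,a}$ for any $a<1$.*

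Let $c_k$ be the $k$-th Gutt–Hutchings capacity [GH]. On convex bodies it equals the $k$-th Ekeland–Hofer capacity and the $k$-th Ekeland–Hofer spectral invariant [GR, Ma].

**Corollary D.** *Let $n\geq 2$ and $2\le\ell\le\infty$. A smooth strongly convex body $K_0\subset\mathbb R^{2n}$ is a $C^\ell$-local maximizer of $c_k^n/\operatorname{vol}$ if and only if $c_k(K_0)=c_{k+n-1}(K_0)$.*

For example, for positive integers $m_j$, the ellipsoid $E(1/m_1,\dots,1/m_n)$ is a local maximizer for $k=\sum m_j-n+1$.

I do not know whether tameness can be dropped when $n\ge3$.

**Sources of the method.** Lemma 1 is a version of Bottkol's reduction [Bo]. The averaging and Moser arguments of §§2–3 adapt the scheme of [AB, ABE] to locally free actions. The crossing count in §4 is inspired by Arnold's interpretation of helicity as average linking [Ar]. The necessity argument in §5 follows [APB, ALM].

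**Conventions.** We scale a Besse form $\lambda_0$ to have minimal common period $1$, so $T\in\mathbb N$. Its flow $\sigma_t$ is an effective isometric action of $S^1=\mathbb R/\mathbb Z$. "Invariant" refers to this action, and a bar denotes the average over it. Put $\mu_0=\lambda_0\wedge d\lambda_0^{n-1}$. Constants $c,C>0$ never depend on $\lambda$, and $\delta$ is always small.

## 2. Reduction and averaging

**Lemma 1.** *Let $X$ be a smooth vector field with $\delta=\|X-R_0\|_{C^1}$ small. There exist a diffeomorphism $u$, an invariant function $h$ and an invariant section $V$ of $\xi$, all smooth, such that:*

(a) $\operatorname{dist}_{C^1}(u,\mathrm{id})+\|h-1\|_{C^0}+\|V\|_{C^1}\le C\delta$;

(b) $|h\,u^*X-R_0-V|\le C\delta|V|$ *pointwise;*

(c) *the periods of $X$ in the fixed interval around $T$ are the numbers $Th(x)$ with $V(x)=0$.*

*Proof.* For $x\in Y$, $t\in\mathbb R/T\mathbb Z$, and small $y\in T_xY$ and $a\in\mathbb R$, define vectors in $T_xY$ by
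$$E=(\exp_x^*R_0)(y),\qquad G=(\exp_x^*\sigma_t^*(X-R_0))(y),$$
$$N(t,x,y,a)=a(E-R_0(x))+(1+a)G.$$
For a loop $\gamma(t)=\sigma_t\exp_xy(t)$, differentiation gives
$$(1+a)X(\gamma)-\dot\gamma=d\sigma_t\,(d\exp_x)_y\,[\,aR_0(x)+N-\dot y\,].\tag{2}$$
Let $\langle N\rangle$ be the mean of $t\mapsto N(t,x,y(t),a)$, and let $\mathcal IN$ be the mean-zero primitive of $N-\langle N\rangle$. On $C^0(\mathbb R/T\mathbb Z,T_xY)\times\mathbb R$ consider the fixed point problem
$$y=\mathcal IN,\qquad a=-\lambda_0(\langle N\rangle).\tag{3}$$

Work in local orthonormal frames whose first vector is $R_0$. For $|y|+|a|\le r$ we have
$$|N|+|\partial_xN|\le C(r^2+\delta),\qquad |\partial_{(y,a)}N|\le C(r+\delta).$$
So, for a fixed small $r$ and all small $\delta$, the right side of (3) is a $\frac12$-contraction of the ball of radius $r$. It moves the origin by $O(\delta)$, so its fixed point $(y_x,a_x)$ is $O(\delta)$. By the implicit function theorem, the fixed point is smooth in $x$, with derivative $O(\delta)$. Put
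$$u(x)=\exp_xy_x(0),\qquad h(x)=1+a_x,\qquad V(x)=a_xR_0(x)+\langle N\rangle\in\xi_x .$$
Then (a) holds, and in particular $u$ is a diffeomorphism.

Since $\sigma_s$ is an isometry, $N(t,\sigma_sx,d\sigma_sy,a)=d\sigma_sN(t+s,x,y,a)$. Uniqueness gives $y_{\sigma_sx}(t)=d\sigma_sy_x(t+s)$ and the invariance of $h$ and $V$. Hence $u(\sigma_tx)=\sigma_t\exp_xy_x(t)$, and (2) at $t=0$ reads
$$hX(u(x))-du(R_0)=(d\exp_x)_{y_x(0)}V.$$
Applying $du^{-1}$ proves (b). It also shows that $u(x)$ has period $Th(x)$ when $V(x)=0$.

Conversely, let $T(1+a)$ be a period in the fixed interval. By compactness, $a\to0$ as $\delta\to0$. Let $\gamma$ be a $T$-periodic orbit of $(1+a)X$. The loop $\sigma_{-t}\gamma(t)$ has diameter $O(|a|+\delta)$. Let $x$ minimize the mean squared distance to this loop. Then $y(t)=\exp_x^{-1}\sigma_{-t}\gamma(t)$ is small and has mean zero. By (2), the pair $(y,a)$ solves (3) and $V(x)=0$. ∎

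Apply the lemma to $X=R_\lambda$. Put $\beta=u^*\lambda$, $\omega=d\beta$ and $\theta=\iota_{R_0}\omega$. By (b), the kernel of $\omega$ is spanned by a field
$$W=R_0+w,\qquad w\in\xi,\qquad |w-V|\le C\delta|V|,\qquad \beta(W)=1+O(\delta).$$
Define the invariant function $S=\bar\beta(R_0)$. Since $\mathcal L_{R_0}\bar\beta=0$,
$$\theta=-\iota_w\omega,\qquad dS=-\bar\theta .\tag{4}$$
On $\{V=0\}$ we have $dS=0$ and $S=h$. Write $S_-=\min S$, $S_+=\max S$ and $\Delta=S_+-S_-$. In both admissible cases we shall check that $dS\neq0$ wherever $V\neq 0$. Lemma 1(c) then gives
$$\operatorname{Crit}S=\{V=0\},\qquad T_\pm=TS_\pm,\qquad S=1+O(\delta).\tag{5}$$

Integration by parts gives $\beta-\bar\beta=\int_0^1(t-\frac12)\sigma_t^*\mathcal L_{R_0}\beta\,dt$. Therefore
$$\beta=\bar\beta+\eta+df,\qquad \eta=\int_0^1(t-\tfrac12)\sigma_t^*\theta\,dt,\qquad f=\int_0^1(t-\tfrac12)\,\beta(R_0)\circ\sigma_t\,dt.\tag{6}$$
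Note that $\eta(R_0)=0$ and $\bar\eta=0$.

## 3. Theorem A for tame forms

In this section constants may depend on $\Lambda$. By Lemma 1(a), $\beta$ is $2\Lambda$-tame, and hence so is $\bar\beta$. By (4), $dS(JV)$ is the average of $\omega(w,JV)\ge c|V|^2$. Thus
$$c|V|\le|dS|\le C|V|,\qquad |\theta|+|\eta|\le C|V|,$$
and (5) holds.

The function $|V|$ is $C\delta$-Lipschitz. From a point $x$ with $V(x)\ne0$, follow $\pm\nabla S/|\nabla S|$ for a length $|V(x)|/(2C\delta)$. Along this path $|V|\ge|V(x)|/2$, so $S$ changes by at least $c|V(x)|^2/\delta$. This proves an inequality of Glaeser type:
$$|V|^2\le C\delta\,\min\{S-S_-,\ S_+-S\}.\tag{7}$$

Suppose that a 1-form $\gamma$ satisfies the tameness bounds with a uniform constant, together with $\gamma(R_0)\ge\frac12$ and $|\iota_{R_0}d\gamma|\le C|V|$. Then $d\gamma|_\xi$ has a uniformly bounded inverse. So $\ker d\gamma$ is spanned by $R_0+w'$ with $w'\in\xi$ and $|w'|\le C|V|$, and $\gamma(R_0+w')\ge\frac14$. In particular $\gamma$ is contact. This applies to the paths in Steps 1 and 2, whose differentials are convex combinations of $\omega$ and $\bar\omega$.

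*Step 1.* Let $\gamma_s=\bar\beta+\eta+s\,df$ for $s\in[0,1]$. The isotopy generated by $-fR_{\gamma_s}$ pulls $\gamma_1=\beta$ back to $\gamma_0=\bar\beta+\eta$.

*Step 2.* Let $\beta_s=\bar\beta+s\eta$, with Reeb field $R_{\beta_s}$. Since $\eta(R_0)=0$, we have $|\eta(R_{\beta_s})|\le C|V|^2$. Define $Z_s\in\ker\beta_s$ by
$$\iota_{Z_s}d\beta_s=\eta(R_{\beta_s})\beta_s-\eta .$$
Then $|Z_s|\le C|V|$. By Gronwall's inequality, the isotopy $\psi_s$ generated by $Z_s$ satisfies $|V|\circ\psi_s\le2|V|$. As in Gray's theorem,
$$\psi_1^*\beta_1=e^g\bar\beta,\qquad g=\int_0^1\eta(R_{\beta_s})\circ\psi_s\,ds,\qquad |g|\le C|V|^2.$$

*Step 3.* The invariant form $\alpha=\bar\beta/S$ has $\alpha(R_0)=1$, hence $\iota_{R_0}d\alpha=0$. Also $d\alpha=\bar\omega/S+O(\delta)$ uniformly tames $J$ on $\xi$. So $\alpha\wedge d\alpha^{n-1}\ge c\mu_0$, and all the forms $(1-s)\lambda_0+s\alpha$ are contact with Reeb field $R_0$. The construction of Step 2 applied to this path gives a diffeomorphism $\Theta$ with $\Theta^*\alpha=\lambda_0$.

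Put $F_1=Se^g$. Composing these maps with $u$, we obtain a diffeomorphism $\Psi$ with
$$\Psi^*\lambda=\Theta^*(F_1\alpha)=(F_1\circ\Theta)\lambda_0,\qquad |F_1-S|\le\tfrac12\min\{S-S_-,\ S_+-S\}.\tag{8}$$
The inequality follows from (7). This proves the two assertions after (1), and it gives
$$\operatorname{vol}(\lambda)-S_-^n\operatorname{vol}(\lambda_0)=\int(F_1^n-S_-^n)\,\alpha\wedge d\alpha^{n-1}\ge c\int(S-S_-)\mu_0 .$$

Suppose $\Delta>0$, and let $\gamma_+$ be an orbit on which $S=S_+$. Since $|dS|\le C\delta\operatorname{dist}(\cdot,\gamma_+)$, we have $S_+-S\le C_1\delta\operatorname{dist}(\cdot,\gamma_+)^2$. Hence $r=(\Delta/(2C_1\delta))^{1/2}$ is at most $\operatorname{diam}Y$, and $S-S_-\ge\Delta/2$ on the $r$-neighbourhood of $\gamma_+$. Flow boxes of uniform size show that this neighbourhood has volume at least $cr^{2n-2}$. Thus
$$\int(S-S_-)\mu_0\ge c\Delta^n/\delta^{n-1}.$$
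This is the lower bound in (1). Exchanging minimum and maximum gives the upper bound. ∎

## 4. Theorem A in dimension three

Let $n=2$, and assume only that $\delta$ is small. Orient $Y$ by $\mu_0$.

### 4.1. A volume identity

We have $\omega=q\,\iota_W\mu_0$ for a nowhere vanishing function $q$, on which we have no bounds. Then $\theta=-q\,\iota_wd\lambda_0$. Since $q$ has constant sign, (4) gives
$$|dS-\bar q\,\iota_Vd\lambda_0|\le C\delta\,|\bar q|\,|V|.\tag{9}$$
Hence (5) holds.

Write $\bar\beta=S\lambda_0+b$, where $b$ is invariant and $b(R_0)=0$. Contracting with $R_0$ shows that $b\wedge db=b\wedge d\lambda_0=0$. Put
$$\mu=\lambda_0\wedge\bar\omega=\bar q\mu_0=S\mu_0+\lambda_0\wedge db.$$
By Stokes' theorem,
$$\int\mu=\int S\mu_0>0,\qquad \int\bar\beta\wedge\bar\omega=2\int S\mu-\int S^2\mu_0 .$$
In particular $q>0$, and $\beta\wedge\omega=q\beta(W)\mu_0$ is positive.

Since $\bar\eta=0$, we have $\int\eta\wedge\bar\omega=0$. So (6) gives $\operatorname{vol}(\lambda)=\int\bar\beta\wedge\bar\omega+Q$, where $Q=\int\eta\wedge\omega$. Consequently
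$$\operatorname{vol}(\lambda)-S_\pm^2\operatorname{vol}(\lambda_0)=\mp2I_\pm-\int(S-S_\pm)^2\mu_0+Q,\qquad I_\pm=\int|S-S_\pm|\,\mu .\tag{10}$$

**Lemma 2.** $\Delta^2\le C\delta I_\pm$.

**Lemma 3.** *For $\delta$ small, $|Q|\le\frac12I_\pm$.*

Given these lemmas, the right side of (10) is at least $I_-\ge c\Delta^2/\delta$ for the lower sign. It is at most $-I_+\le-c\Delta^2/\delta$ for the upper sign. This is (1).

If $\Delta=0$, then $V=0$. So $\beta/S$ has Reeb field $R_0$, and its differential is a positive multiple of $d\lambda_0$. The argument of Step 3 then pulls $\beta/S$ back to $\lambda_0$. It remains to prove the two lemmas.

### 4.2. Proof of Lemma 2

Let $H=(S-S_\pm)^2$, and let $H_Y$ be its mean over $Y$. The gradient bound for the Green function of a closed 3-manifold [Au, Theorem 4.13] gives
$$|H(x)-H_Y|\le C\int_Y|dH|(y)\operatorname{dist}(x,y)^{-2}\mu_0(y).$$
Let $\gamma(t)=\sigma_tx_0$ be an orbit in $\{V=0\}$. Divide $[0,1]$ into a bounded number of intervals on which $\gamma$ is uniformly bi-Lipschitz. On each of them,
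$$\operatorname{dist}(\gamma(t),y)\ge c\,(\operatorname{dist}(y,\gamma)+|t-t_*|),$$
where $t_*$ minimizes the left side on that interval. Hence $\int_0^1\operatorname{dist}(\gamma(t),y)^{-2}dt\le C/\operatorname{dist}(y,\gamma)$.

By (9) and Lemma 1(a), $|dH|\le C\delta\operatorname{dist}(\cdot,\gamma)\,|S-S_\pm|\,\bar q$. Averaging the Green estimate over $x\in\gamma$ therefore gives $|H(\gamma)-H_Y|\le C\delta I_\pm$. Apply this to a minimizing and a maximizing orbit of $S$. The two values of $H$ differ by $\Delta^2$. ∎

### 4.3. Proof of Lemma 3

Fix $L\ge1$. We prove that $|Q|\le CI_\pm/L$ when $\delta$ is small in terms of $L$. All constants below are independent of $L$, so this suffices.

**Coordinates.** Let $Y_s$ be the union of the finitely many non-free orbits. Along such an orbit the isotropy group rotates $\xi$ nontrivially, so $V=0$ there. Put $d_s=\min\{1,\operatorname{dist}(\cdot,Y_s)\}$. Then $|V|\le C\delta d_s$. By the slice theorem, the map
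$$(z,t)\mapsto\sigma_t\exp_xz,\qquad z\in\xi_x,\ t\in S^1,$$
is an embedding for $|z|<c\,d_s(x)$. For $|z|$ below a constant independent of $x$, it is a local diffeomorphism with uniform bounds on it and on its local inverses.

Suppose $v=|V(x)|>0$, and put $r=Lv$. The map is then an embedding for $|z|<20r$, and $z$ is a normal coordinate on $Y/S^1$. Use the basis $e_1=V(x)/v$, $e_2=Je_1$, and put $D_j=\{|z_1|,|z_2|<jr\}$.

On $D_{10}\times S^1$, the field $W$ is a positive multiple of $\partial_t+A(z,t)$, where $A$ is tangent to the $z$-plane. Lemma 1 gives
$$|A-ve_1|\le CL\delta v\le v/20.\tag{11}$$
Write $\omega=p\,\iota_{\partial_t+A}(dt\wedge dz_1\wedge dz_2)$, with $p>0$. Then
$$\theta=-p(A_1dz_2-A_2dz_1),\qquad \partial_2S=\int_0^1pA_1\,dt>0,\qquad |\partial_1S|\le\tfrac1{10}\partial_2S .$$
The annulus $\Sigma=\{z_1=0,\ |z_2|<2r\}\times S^1$ has $|\omega|$-area $m=S(0,2r)-S(0,-2r)$.

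**A lower bound.** For $|z_1|<r$ we have $S(z_1,3r)-S(z_1,-3r)\ge m$. As $S-S_\pm$ has constant sign, $\int_{-3r}^{3r}|S-S_\pm|\,\partial_2S\,dz_2\ge m^2/2$. By (9), $\mu\ge(c/v)\,\partial_2S\,dz\,dt$. Integrating in $z_1$ gives
$$\int_{D_3\times S^1}|S-S_\pm|\,\mu\ge cLm^2.\tag{12}$$

**An upper bound.** Let $\chi(z)$ be supported in $D_1$, with $0\le\chi\le1$ and $|d\chi|\le C/r$. We claim that
$$\Big|\int\chi\,\eta\wedge\omega\Big|\le Cm^2.\tag{13}$$
Let $\kappa$ be the 1-periodic function equal to $t-\frac12$ on $(0,1)$. A tilde on $p$ or $A$ means evaluation at $(z,\tilde t)$. By (6),
$$\int\chi\,\eta\wedge\omega=\int\chi(z)\,\kappa(\tilde t-t)\,p\tilde p\,\det(A,\tilde A)\,dz\,dt\,d\tilde t .$$

Let $\mathcal B$ be the union of the $W$-trajectories through $\Sigma$, restricted to $|z_1|<2r$. By (11), $D_1\times S^1\subset\mathcal B\subset D_3\times S^1$. The projection $P:\mathcal B\to\Sigma$ along trajectories satisfies $P^*(\omega|_\Sigma)=\omega$. Wherever $(z,t)$ and $(z,\tilde t)$ both lie in $\mathcal B$, put
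$$\Pi(z,t,\tilde t)=(P(z,t),P(z,\tilde t))\in\Sigma\times\Sigma.$$
Pulling back the product area form shows that the Jacobian of $\Pi$, relative to the measure $|\omega|\otimes|\omega|$, is $p\tilde p\,|\det(A,\tilde A)|$. This measure has total mass $m^2$. By the area formula and Sard's theorem, (13) follows once we bound
$$\sum_{\Pi^{-1}(a,\tilde a)}\chi(z)\,\kappa(\tilde t-t)\operatorname{sign}\det(A,\tilde A)\tag{14}$$
uniformly over the regular values $(a,\tilde a)$ with $a\ne\tilde a$.

Parametrize the trajectories through $a$ and $\tilde a$ by $s=z_1\in[-r,r]$, as $(s,y(s),t(s))$ and $(s,\tilde y(s),\tilde t(s))$. The nonzero terms of (14) come from zeros of $\tilde y-y$, which we call crossings. At a crossing, $(\tilde y-y)'=\det(A,\tilde A)/(A_1\tilde A_1)\neq0$. So there are finitely many crossings, and their signs alternate.

*Case 1: $\tilde t(s)-t(s)\notin\mathbb Z$ for all $s$.* By (11), $\kappa(\tilde t-t)$ has total variation at most $2r\cdot CL\delta/v\le1$. The function $\chi(s,y(s))$ has total variation at most $C$. An alternating sum of values of a function is bounded by its supremum norm plus its total variation. Hence (14) is bounded by $C$.

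*Case 2: $t(s)=\tilde t(s)=t_*$ for some $s$ and suitable lifts.* We show that there are no crossings. Parametrize the $z$-components by $t$, as solutions $\zeta,\tilde\zeta$ of $\dot z=A(z,t)$ for $|t-t_*|\le3L$. This range covers both arcs, and solutions starting in $D_3$ stay in $D_7$. We have $\tilde\zeta(t_*)-\zeta(t_*)=\varepsilon e_2$ with $\varepsilon\ne0$.

The flow of $u^*R_\lambda$ is $u^{-1}\phi^\tau_\lambda u$. As $\delta\to0$, it converges in $C^1$ to $\sigma_\tau$, uniformly for $|\tau|\le4L$, and its generator converges uniformly to $R_0$. The differential of its Poincaré map from $D_3\times\{t_*\}$ to the level $t$ is the differential of the flow followed by projection along the generator. It is therefore within $\frac1{10}$ of the identity. Since $D_3$ is convex,
$$|\tilde\zeta(t)-\zeta(t)-\varepsilon e_2|\le|\varepsilon|/10\qquad(|t-t_*|\le3L).$$
A crossing $\zeta(t_1)=\tilde\zeta(t_2)$ would give $\tilde\zeta(t_1)-\zeta(t_1)=\tilde\zeta(t_1)-\tilde\zeta(t_2)$. The left side satisfies $|z_2|>|z_1|$. By (11), the right side satisfies $|z_2|\le|z_1|$. This contradiction completes the proof of (13).

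**Summation.** On the surface $B^*=\{V\ne0\}/S^1$, the function $r=L|V|$ is $\frac1{100}$-Lipschitz for the quotient distance. Choose a maximal family of disjoint discs with centres $b_i$ and radii $r_i/10$, where $r_i=r(b_i)$. The concentric discs of radii $r_i/2$ cover $B^*$. Those of radii $5r_i$ have uniformly bounded overlap, by comparison of areas.

Take a partition of unity $\chi_i$ on $B^*$, supported in the discs of radii $r_i$, with $|d\chi_i|\le C/r_i$. Since $\eta=0$ on $\{V=0\}$, (13) and (12) give
$$|Q|\le C\sum_im_i^2\le CI_\pm/L .$$
This proves Lemma 3 and completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

The circle $\mathbb R/t\mathbb Z$ acts on $\operatorname{Fix}\phi_\lambda^t$. For a compact invariant subset $A$, let $e\in H^2_{S^1}(A;\mathbb Q)$ be the Euler class in equivariant Alexander–Spanier cohomology. The Fadell–Rabinowitz index is $\operatorname{ind}A=\min\{j\geq 0:e^j=0\}$. It is monotone under equivariant maps and subadditive. For an invariant smooth function $S$ on a closed manifold $M$ with a locally free circle action, it satisfies the Lusternik–Schnirelmann inequality
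$$\sum_a\operatorname{ind}\big(\operatorname{Crit}S\cap S^{-1}(a)\big)\ge\operatorname{ind}M;\tag{15}$$
see [FR]. Each component $M$ of $\operatorname{Fix}\sigma_t$ is a closed contact submanifold. Its Euler class is a nonzero multiple of the basic class $[d\lambda_0]$, so its index is $(\dim M+1)/2$. Finally, $\nu\ge\hat\nu$, with equality when $\nu$ is finite.

**Sufficiency and part 3.** Let $\lambda_0$ and $T$ be as in part 2. We show that $\hat\tau_k(\lambda)\le T_-$.

Consider the finitely many pairs $(t,M)$, where $0<t<T$ and $M$ is a component of $\operatorname{Fix}\sigma_t$. By invariance, $\nabla S$ is tangent to $M$. So critical points of $S|_M$ are critical points of $S$, and hence zeros of $V$. Thus $u$ maps the critical set of $S|_M$ at level $a$ equivariantly into $\operatorname{Fix}\phi^{at}_\lambda$.

For small $\delta$, different $t$ give different numbers $at$, all smaller than $T_-$. By compactness, $\operatorname{Fix}\phi_\lambda^{at}$ lies in a small neighbourhood of $\operatorname{Fix}\sigma_t$. So different $M$ contribute to different components. Now (15) gives
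$$\sum_{0<t<T_-}\hat\nu(\operatorname{Fix}\phi_\lambda^t)\ge k-1.$$
An orbit of period $T_-$ adds at least one to the count. Hence $\tau_k(\lambda)\le\hat\tau_k(\lambda)\le T_-$, while $\hat\tau_k(\lambda_0)=T$.

A form as in part 1 also satisfies the condition in part 2, and has $\tau_k(\lambda_0)=T$. So part 3, and sufficiency in parts 1 and 2, follow from Theorem A.

**A model perturbation.** By Darboux's theorem on the quotient, a free orbit of a Besse form has a tubular neighbourhood consisting of free orbits, with coordinates $(t,z)\in S^1\times\mathbb C^{n-1}$ in which
$$\lambda_0=dt+\lambda_{\rm st},\qquad\lambda_{\rm st}=\tfrac12\sum(x_jdy_j-y_jdx_j).$$
Fix a smooth function $b$ with $b(0)=1$, $b'<0$ on $[0,1)$ and $b=0$ on $[1,\infty)$. For small $r>0$ and small $\epsilon\ne0$, put
$$\lambda_{\epsilon,r}=\big(1+\epsilon r^2b(|z|^2/r^2)\big)\lambda_0.\tag{16}$$
On $0<|z|<r$, its Reeb flow rotates $z$ with nonzero angular speed $O(\epsilon)$. So, below any fixed period bound and for small $\epsilon$, its closed orbits are of two kinds:

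* the $\lambda_0$-orbits outside the tube $U=\{|z|<r\}$, with unchanged periods;
* the core $z=0$, with periods $j(1+\epsilon r^2)$, $j\in\mathbb N$.

**Necessity.** Let $\lambda_0$ be a $C^\infty$-local maximizer of $\rho_k$ or $\hat\rho_k$. Let $\tau$ be the corresponding value $\tau_k(\lambda_0)$ or $\hat\tau_k(\lambda_0)$.

Suppose that the compact set $\bigcup_{0<t\le\tau}\operatorname{Fix}\phi_{\lambda_0}^t$ misses a closed ball. Multiply $\lambda_0$ by a function that is $C^\infty$-close to $1$, less than $1$ in the open ball, and equal to $1$ elsewhere. By compactness, the closed orbits of period at most $\tau$ are unchanged. The volume decreases, contradicting maximality. So every orbit closes by time $\tau$. Thus $\lambda_0$ is Besse, and $\tau\ge1$ in our normalization.

Let $\mathcal N\le k-1$ be the count over periods strictly below $\tau$. Pass to (16) with small $\epsilon<0$, which decreases the volume. The contributions of the non-integer periods of $\lambda_0$ are unchanged.

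Positive integers $j<\tau$ can occur only for $\hat\nu$. For each of them, $\hat\nu(Y)=n$ is replaced by $1+\hat\nu(Y\setminus U)\le n$. The last inequality holds because $(Y\setminus U)/S^1$ is a connected orbifold with nonempty boundary, so its top rational cohomology vanishes.

Therefore the new count below $\tau$ is at most $\mathcal N$ if $\tau\notin\mathbb N$, and at most $\mathcal N+1$ if $\tau\in\mathbb N$. Maximality forces it to be at least $k$. Hence $\tau$ is a common period and $\mathcal N=k-1$. For $\rho_k$ we also have $\tau=1$, since $\nu(Y)=\infty$. ∎

## 6. Proof of Proposition C

For (16) with $\epsilon>0$ we have $\|\lambda_{\epsilon,r}-\lambda_0\|_{C^2}+\delta\le C\epsilon$, $T_-=T$ and $T_+=T(1+\epsilon r^2)$. Hence
$$\frac{\operatorname{vol}(\lambda_{\epsilon,r})}{\operatorname{vol}(\lambda_0)}-1\le C\epsilon r^{2n}\le C\,\frac{(T_+-T_-)^n}{\delta^{n-1}}.$$
So the lower bound in (1) is attained up to a constant for all small $\epsilon$ and $r$. Taking $\epsilon<0$ does the same for the upper bound.

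For the second assertion we use a displacement construction in the style of [ABHS, ABE]. Let $G\ge0$ be a nonzero, compactly supported, radial Hamiltonian on $\mathbb C^{n-1}$. Take it so small that the only fixed points of its time-one map are its critical points. This map displaces some small ball. Choose a Hamiltonian $G_1$ supported in that ball with $\int(G+G_1)<0$.

Let $H_t$ be a smooth 1-periodic Hamiltonian that runs the flow of $G_1$ and then that of $G$, each for unit time. By displacement, its 1-periodic orbits are constant and lie outside the ball. Their actions are $G(z)\ge0$.

In the coordinates above, set $\lambda_\epsilon=\lambda_0+\epsilon^2H_t(z/\epsilon)\,dt$. These forms converge to $\lambda_0$ in $C^{1,a}$ for every $a<1$. Their Reeb orbits in the tube are graphs of rescaled orbits of $H$. A closed orbit winding once has period $1+\epsilon^2G(z/\epsilon)\ge1$. One winding $j\ge2$ times has period $j(1+O(\epsilon^2))$. Thus $\tau_k(\lambda_\epsilon)\ge1=\tau_k(\lambda_0)$. On the other hand, integration by parts gives
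$$\operatorname{vol}(\lambda_\epsilon)-\operatorname{vol}(\lambda_0)=n\epsilon^{2n}\int(G+G_1)\,(d\lambda_{\rm st})^{n-1}<0 .$$
Hence $\rho_k(\lambda_\epsilon)>\rho_k(\lambda_0)$. ∎

## 7. Proof of Corollary D

Place the origin inside $K_0$, and let $\lambda_0$ be the standard contact form on $Y=\partial K_0$. Star-shaped domains correspond to forms $F\lambda_0$ with $F>0$, and their volume is proportional to the contact volume. We use three known facts.

* **(F1)** $c_k(F\lambda_0)$ is a period of $F\lambda_0$. It is nondecreasing in $k$, and monotone and 1-homogeneous in $F$, hence $C^0$-continuous [GH]. Since the set of periods is nowhere dense, $c_k$ is invariant under contact isotopies.
* **(F2)** For a strongly convex body, $c_i=c_{i+1}$ implies that there are infinitely many orbits of period $c_i$ [EH]. If $c_i=c_{i+n-1}$, then $c_i$ is a common period [GGM].
* **(F3)** For a strongly convex Besse body, each common period occurs exactly $n$ times in the sequence $(c_i)$ [MR].

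Facts (F2) and (F3) are proved for the spectral invariants, which equal the $c_i$ by [Ma].

**Sufficiency.** Let $T=c_k(K_0)=c_{k+n-1}(K_0)$, which is a common period by (F2). By Theorem A, it suffices to show that $c_k(\lambda)\le T_-$ for forms $\lambda$ with kernel $\xi$ that are $C^2$-close to $\lambda_0$. A statement of this kind is obtained in [BBLM] through Clarke duality. We give a direct proof.

The construction of §§2–3 depends smoothly on parameters and gives $\Psi=\mathrm{id}$ at $\lambda_0$. Applying it along the segment from $\lambda_0$ to $\lambda$ shows that $\Psi$ is contact isotopic to the identity.

For smooth $\varphi$ on $[S_-,S_+]$ with $\varphi(S_-)=S_-$ and $0\le\varphi'\le2$, put
$$\lambda_\varphi=\Theta^*(\varphi(S)\alpha)=\varphi(S\circ\Theta)\lambda_0 .$$
By (8) and (F1), $c_k(\lambda)\le c_k(\lambda_\varphi)$ when $\varphi'\equiv2$. We show that $c_k(\lambda_\varphi)=TS_-$ for every such $\varphi$.

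Define $Z\in\ker\alpha$ by $\iota_Zd\alpha=dS$. It is invariant and preserves $S$. The Reeb field of $\varphi(S)\alpha$ is
$$R_0/\varphi(S)+\varphi'(S)Z/\varphi(S)^2.$$
As $\lambda\to\lambda_0$ in $C^2$, we have $\alpha\to\lambda_0$ and $\omega,d\alpha\to d\lambda_0$ uniformly. So (4) gives $Z=V+o(|V|)$.

Suppose $\varphi'>0$. A point $x$ of period $T+O(\delta)$ satisfies $\phi_Z^s(x)=\sigma_t(x)$ for some $0<s\le3T$ and $t=O(\delta)$. In a flow box for $R_0$ centred at $x$, the right side is $tR_0(x)$. Since $V$ is $C^1$-small, the left side is $sV(x)+o(s|V(x)|)$. As $V\perp R_0$, this forces $V(x)=0$ and $t=0$.

By (F1), it follows that $c_k(\lambda_\varphi)=T\varphi(a)$ for a critical value $a$ of $S$. This value depends continuously on $\varphi$, so it is constant by Sard's theorem. By continuity, the same formula holds when $\varphi'\ge0$.

Suppose $a>S_-$. Take $\varphi=S_-+\epsilon\varphi_0$, where $\varphi_0$ is nondecreasing, vanishes at $S_-$ and equals $1$ on $[a,S_+]$. For small $\epsilon>0$ the corresponding body is strongly convex, and monotonicity gives
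$$c_k(\lambda_\varphi)=T(S_-+\epsilon)\ge c_{k+n-1}(\lambda_\varphi).$$
By (F2), $T(S_-+\epsilon)$ is a common period. But an orbit minimizing $S\circ\Theta$ has period $TS_-$, and it cannot also have period $T\epsilon$ when $\epsilon$ is small. Thus $a=S_-$.

**Necessity.** Let $K_0$ be a local maximizer and put $T=c_k(K_0)$. Suppose $\operatorname{Fix}\phi^T_{\lambda_0}\ne Y$. Decrease $\lambda_0$ slightly on a small ball disjoint from this set. The periods near $T$ are unchanged, so $c_k$ is unchanged by (F1), while the volume decreases. This contradicts maximality, so $T$ is a common period.

Let $i\le k$ be the least index with $c_i(K_0)=T$. By (F3), $c_{i+n-1}(K_0)=T$. Suppose $i<k$, and use (16) with small $\epsilon<0$. Its only periods near $T$ are $T$ and $T(1+\epsilon r^2)$, and a single orbit has the latter period. By (F1) and (F2), the perturbed body has $c_{i+1}=\dots=c_k=T$. Its volume is smaller, which is a contradiction. So $i=k$. ∎
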